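\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\M}{\mathcal M}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\journal{arXiv}

\begin{document}
\begin{frontmatter}
\title{Brazovskii's fluctuation-induced transition in the stochastic Swift--Hohenberg equation via amplitude equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Swift--Hohenberg equation with weak space-time white noise on large domains in two and three dimensions. Brazovskii (1975) and Swift and Hohenberg (1977) predicted that noise delays the supercritical bifurcation to stripes and makes it discontinuous. We prove this prediction in the weak noise limit, with no upper bound on the size of the domain.

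We derive an amplitude equation in which the stripes are coupled to a Gaussian background, and we determine which of its equilibria the invariant measure selects. Below an explicit threshold the local limit of the invariant measure is a Gaussian random wave. Above the threshold it is the sum of such a wave and a single stripe pattern, whose amplitude jumps at the threshold. As an example we give the numerical values for convection rolls and for lamellae.
\end{abstract}
\end{frontmatter}

\section{Introduction}

The subject of this paper is the stochastic Swift--Hohenberg equation
\begin{equation}\label{SH}
du=\big[-(1+\Delta)^2u+\eps^2\nu u-u^3\big]dt+\sqrt2\,\eps^{3/2}\,dW
\end{equation}
on a large torus of dimension $d=2$ or $d=3$. Here $W$ is a cylindrical Wiener process, $\eps>0$ is small, and $\eps^2\nu$ is the distance from the deterministic change of stability. We ask how patterns appear when $\nu$ is increased.

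Without noise, stripes bifurcate at $\nu=0$ and their amplitude grows continuously from zero. However, all wave vectors on the unit sphere become critical at once, and noise excites all of them. Using a self-consistent (Hartree) approximation, Brazovskii \cite{Br} concluded that these fluctuations move the onset to some $\nu_c>0$ and turn it into a first-order transition. Swift and Hohenberg \cite{SH} introduced \eqref{SH} to make the same prediction for convection. It became the standard fluctuation theory of block copolymers \cite{FH}, and there is experimental support both there \cite{BRFG} and in convection \cite{OA}. See also \cite{HS}. We are not aware of a mathematical proof.

Amplitude equations are the usual rigorous tool close to a change of stability. On bounded domains they were justified for additive noise in \cite{BMS}, for invariant measures in \cite{BH}, and for general multiplicative noise by Fu and Bl\"omker \cite{FB}. In these works the kernel of the linear operator is finite-dimensional. For large or unbounded one-dimensional domains, with the same noise scaling as in \eqref{SH}, one obtains a stochastic Ginzburg--Landau equation \cite{BHP,BBS}. A shift of the bifurcation by white noise is discussed in \cite{BB}. These theorems do not cover a whole sphere of critical wave vectors, which is the source of Brazovskii's effect.

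For the dynamics we follow the scheme of \cite{FB}: split the solution into a dominant pattern and a remainder with linear dynamics, and keep only the resonant part of the cubic term. Here the remainder is a Gaussian field of the same size as the pattern. It acts on the amplitude multiplicatively, through its square. This leads to our first result, Theorem \ref{thm1}, which justifies a self-consistent amplitude equation on the natural slow time-scale.

That equation is bistable, so an approximation on finite time intervals cannot tell which state prevails. Our main result, Theorem \ref{thm2}, settles this question. It gives the limit of the free energy, the exact threshold $\nu_c$, and the local limits of the invariant measure on both sides of $\nu_c$. Gaussian trial states show at once that Brazovskii's formula is an upper bound for the free energy. The problem is the lower bound, which has to exclude every other state, Gaussian or not.

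For this we need a splitting for an arbitrary state, and no spectral projection provides it, because pattern and background occupy the same Fourier shell. We define the pattern as the conditional mean of the field given a few very noisy observations. These cost a negligible amount of entropy, and we prove that what remains is conditionally Gaussian at each point. Conditioning on a weak Gaussian observation is a device of Eldan \cite{El}, see also \cite{AM}. It belongs to the circle of ideas on nonlinear large deviations \cite{CD}, and a related use of Gaussian perturbations appears in \cite{La}. Gaussianity is then obtained from a Stein equation \cite{St}.

Section 2 fixes the setting. In Section 3 we derive the amplitude equation formally and state the results. They are proved in Section 4. Section 5 gives the resulting numbers for rolls and lamellae.

\section{Setting and assumptions}

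All limits are taken as $\eps\to0$, unless stated otherwise.

\begin{assumption}[Domain]
The domain is $\mathbb T_L=(\R/L\mathbb Z)^d$ with $d\in\{2,3\}$, where $L=L_\eps$ satisfies $\eps L\to\infty$.
\end{assumption}

There is no upper bound on $L$. The results therefore also cover the order of limits in which first $L\to\infty$ and then $\eps\to0$.

\begin{assumption}[Parameter and noise]
In \eqref{SH} the parameter $\nu$ is replaced by a family $\nu_\eps\to\nu\in\R$. The process $W$ is a standard cylindrical Wiener process on $L^2(\mathbb T_L)$.
\end{assumption}

We put
\[
D=\eps^{-1}(1+\Delta),\qquad D_k=\eps^{-1}(1-|k|^2),\qquad n=\eps L^d,
\]
where $k$ runs through $(2\pi/L)\mathbb Z^d$. The number of critical modes is of order $n$. For $K\ge1$ let $P_c$ be the orthogonal projection onto the modes in $\Lambda=\{k:|D_k|\le K\}$. We write $\langle f\rangle$ for the mean of $f$ over $\mathbb T_L$. For a random field $f$ we set
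\[
\bE f=\E\langle f\rangle,\qquad \|f\|_p=(\bE|f|^p)^{1/p}.
\]
Constants $C$ depend neither on $\eps$ nor on $K$. Constants $c$ may depend on $K$, but not on $\eps$.

With $u(t)=\eps v(\eps^2t)$, equation \eqref{SH} becomes
\begin{equation}\label{v}
dv=[-D^2v+\nu_\eps v-v^3]\,dT+\sqrt{2/\eps}\,d\tilde W,
\end{equation}
where $\tilde W(T)=\eps W(\eps^{-2}T)$. For $r>0$ let $\gamma_r$ be the centred Gaussian measure with covariance operator $\eps^{-1}(D^2+r)^{-1}$. It lives on continuous functions because $d\le3$. By the standard theory of gradient systems \cite{DZ}, equation \eqref{v} is globally well posed and has the unique invariant measure
\begin{equation}\label{mu}
\mu(dv)=Z^{-1}e^{-n\langle U(v)\rangle}\gamma_1(dv),\qquad U(v)=\tfrac14v^4-\tfrac12(\nu_\eps+1)v^2 .
\end{equation}
The free energy is $f_\eps=-n^{-1}\log Z$.

Let $\varsigma$ be the uniform probability measure on $S^{d-1}$, and let
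\[
\alpha=\frac{\pi|S^{d-1}|}{2(2\pi)^d},\qquad\text{so }\alpha=\frac14\ \ (d=2),\qquad \alpha=\frac1{4\pi}\ \ (d=3).
\]
The \emph{Gaussian random wave} $\mathcal B$ is the centred stationary Gaussian field on $\R^d$ with covariance $\int e^{ik\cdot x}\varsigma(dk)$.

\begin{lemma}\label{count}
Let $g(k,\lambda)$ be continuous with $|g|\le C(1+\lambda^2)^{-1}$. Then
\[
\frac1n\sum_kg(k,D_k)\to\frac\alpha\pi\int_\R\int g(k,\lambda)\,\varsigma(dk)\,d\lambda .
\]
This remains true if $g$ is multiplied by the indicator of an interval in $\lambda$.
\end{lemma}
\begin{proof}
For bounded $\lambda$ this is a Riemann sum over a shell whose thickness, of order $\eps$, is much larger than the mesh $2\pi/L$. The tail is controlled by $\#\{k:|D_k|\le\lambda\}\le Cn\lambda^{3/2}$ for $\lambda\ge1$.
\end{proof}

In particular, the covariance function of $\gamma_r$ converges to that of $\sqrt s\,\mathcal B$ with $s=\alpha/\sqrt r$. Moreover,
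\begin{equation}\label{dens}
\frac1n\log\frac{d\gamma_r}{d\gamma_1}(v)=\frac{1-r}2\langle v^2\rangle+\ell_\eps(r),\qquad
\ell_\eps(r)=\frac1{2n}\sum_k\log\frac{D_k^2+r}{D_k^2+1},
\end{equation}
and $\ell_\eps(r)\to\alpha(\sqrt r-1)$ locally uniformly in $r>0$. We will need the Legendre transform
\begin{equation}\label{h}
h(s)=\sup_{r>0}\Big\{\alpha(\sqrt r-1)+\frac{1-r}2s\Big\}=\frac{\alpha^2}{2s}+\frac s2-\alpha,\qquad h(0)=\infty .
\end{equation}

We use three classical facts. The first is the Gibbs variational principle for the relative entropy,
\begin{equation}\label{gibbs}
f_\eps=\min_\pi\Big\{\frac1n\Ent(\pi|\gamma_1)+\int\langle U(v)\rangle\,\pi(dv)\Big\},
\end{equation}
where the minimum is attained at $\pi=\mu$. The second is Talagrand's inequality \cite{Ta,FU}: any probability measure $\pi$ has a coupling $v\sim\pi$, $\zeta\sim\gamma_r$ with
\begin{equation}\label{tal}
\|D(v-\zeta)\|_2^2+r\|v-\zeta\|_2^2\le\frac2n\Ent(\pi|\gamma_r).
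\end{equation}
The third is the Golden--Thompson inequality $\Tr e^{-(A+B)}\le\Tr(e^{-A}e^{-B})$, which we apply with $A$ a positive multiple of $D^2$ and $B$ bounded and self-adjoint \cite{Si}.

\section{Formal derivation and the main results}

Let $k_\eps$ be a lattice vector closest to $(1,0,\dots,0)$. Then $D_{k_\eps}\to0$ by Assumption 1. We insert into \eqref{v} the ansatz
\begin{equation}\label{ansatz}
v(T,x)\approx b(T)\cos(k_\eps\cdot x)+\zeta(T,x),
\end{equation}
where $\zeta$ is a centred Gaussian field with covariance $\eps^{-1}\Gamma(T,D)$ and pointwise variance close to $s(T)$. The resonant part of the cubic term is
\[
\big(\tfrac34b^2+3s\big)\,b\cos(k_\eps\cdot x)+\big(\tfrac32b^2+3s\big)\zeta .
\]
Dropping the rest gives the \emph{amplitude equation}
\begin{equation}\label{AE}
\begin{aligned}
b'&=\big(\nu-3s-\tfrac34b^2\big)b,& r&=3s+\tfrac32b^2-\nu,\\
\partial_T\Gamma&=2-2(\lambda^2+r)\Gamma,& s&=\frac\alpha\pi\int_\R\Gamma(T,\lambda)\,d\lambda,
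\end{aligned}
\end{equation}
together with the linear equation
\begin{equation}\label{zeta}
d\zeta=-(D^2+r(T))\zeta\,dT+\sqrt{2/\eps}\,d\tilde W .
\end{equation}
Time-dependent Hartree equations of this kind are used formally in \cite{GIC}.

Let $\Gamma(0,\cdot)$ be continuous with $0\le\Gamma(0,\lambda)\le C(1+\lambda^2)^{-1}$. Solving the equation for $\Gamma$ by variation of constants turns \eqref{AE} into a fixed point problem for $(b,s)$, which is a contraction for short times. The solution is global, because $s\ge0$ and $r\ge-\nu$ give
\begin{equation}\label{Gam}
|b(T)|\le C,\qquad 0\le\Gamma(T,\lambda)\le C(1+\lambda^2)^{-1}
\end{equation}
on bounded time intervals.

\begin{theorem}\label{thm1}
Let Assumptions 1 and 2 hold and let $(b,\Gamma)$ solve \eqref{AE}. Let $\zeta$ solve \eqref{zeta}, where $\zeta(0)$ is independent of $W$ and centred Gaussian with covariance $\eps^{-1}\Gamma(0,D)$. Let $v$ solve \eqref{v} with $v(0)=b(0)\cos(k_\eps\cdot x)+\zeta(0)$. Then for every $T_0>0$,
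\[
\E\sup_{T\le T_0}\Big\langle\big(v(T)-b(T)\cos(k_\eps\cdot x)-\zeta(T)\big)^2\Big\rangle\to0 .
\]
\end{theorem}

At an equilibrium of \eqref{AE} we have $\Gamma=(\lambda^2+r)^{-1}$ and $r=\alpha^2/s^2$. Write $a=b^2/2$ for the mean square of the stripes. There are two relevant equilibria.

\begin{itemize}
\item The \emph{disordered state} $(s_0,0)$ exists for all $\nu$. Here $s_0$ is the positive root of $3s-\alpha^2/s^2=\nu$.
\item The \emph{striped state} $(s_1,a_1)$ exists for $\nu\ge\nu_*=\frac92(2\alpha^2/3)^{1/3}$. Here $s_1$ is the smaller positive root of $3s+\alpha^2/s^2=\nu$, and $a_1=\frac23(\nu-3s_1)>0$.
\end{itemize}

The choice between them is made by Brazovskii's function
\[
F_\nu(s,a)=\frac{\alpha^2}{2s}-\frac\nu2(s+a)+\frac34s^2+\frac32sa+\frac38a^2,\qquad s>0,\ a\ge0 .
\]

\begin{lemma}\label{min}
Let $\nu_c=3^{17/12}\,2^{-1/6}\alpha^{2/3}$. Then $\nu_c>\nu_*$. The only minimizer of $F_\nu$ is $(s_0,0)$ if $\nu<\nu_c$, and $(s_1,a_1)$ if $\nu>\nu_c$. For $\nu=\nu_c$ the minimizers are these two points, and $s_1+a_1>s_0$.
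\end{lemma}

We can now state the main result. Its proof is given at the end of Section 4.

\begin{theorem}\label{thm2}
Let Assumptions 1 and 2 hold and let $v$ have the invariant law $\mu$. Then
\[
f_\eps\to\min F_\nu-\alpha .
\]
The finite-dimensional distributions of $v$ are tight, and the following holds.
\begin{enumerate}
\item[(i)] If $\nu<\nu_c$, they converge to those of $\sqrt{s_0}\,\mathcal B$.
\item[(ii)] If $\nu>\nu_c$, every limit point is of the form
\[
\sqrt{2a_1}\cos(k\cdot x+\varphi)+\sqrt{s_1}\,\mathcal B(x),
\]
where $k$ is a random unit vector, $\varphi$ is uniform on $[0,2\pi)$, and $k,\varphi,\mathcal B$ are independent.
\item[(iii)] If $\nu=\nu_c$, every limit point of the law of $v(0)$ is a convex combination of the one-point laws in (i) and (ii).
\end{enumerate}
In cases (i) and (ii), with $(s,a)$ the minimizer of $F_\nu$,
\[
\E v(0)^2\to s+a,\qquad \E v(0)^4\to3s^2+6sa+\tfrac32a^2 .
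\]
\end{theorem}

The limiting free energy thus has a kink at $\nu_c$, and both the stripe amplitude and the mean square of the field jump there. Since $\nu_\eps\to\nu_c$ is allowed, part (iii) shows that no fine tuning of the parameter produces stripes of intermediate amplitude.

\begin{remark}[Hysteresis]
By Theorem \ref{thm1}, both states persist on every bounded interval of slow time, wherever they exist. The disordered state is therefore metastable for all $\nu>\nu_c$, and the striped state for $\nu_*<\nu<\nu_c$.
\end{remark}

\begin{remark}[Scope]
The discontinuity is established in the limit $\eps\to0$, as in the van der Waals limit of Lebowitz and Penrose \cite{LP}. We do not prove that the infinite-volume free energy is singular at a fixed $\eps>0$. We also claim no long-range order of the stripes, which is not expected for $d=2$ \cite{TN}.
\end{remark}

\section{Estimates and proofs}

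Let $\M=e^{\Delta/\eps}$. This operator averages over the length $\eps^{-1/2}$, which lies between the wavelength and the correlation length $\eps^{-1}$. The first lemma identifies the non-resonant terms. It is the place where $d\ge2$ is essential.

\begin{lemma}\label{nonres}
Fix $K$. Let $G$ be a centred Gaussian field with covariance operator $\eps^{-1}g(D)$, where $0\le g\le c\,1_{[-K,K]}$, and let $\Sigma_G$ be its covariance function. Let $R$ be a complex random field. The following limits hold uniformly over complex random fields $\phi$ that are independent of $(G,R)$ and satisfy $|\phi|\le1$.
\begin{enumerate}
\item[(a)] $\|P_c((\phi-\M\phi)G)\|_2\to0$.
\item[(b)] If $|\E\,\overline{R(x)}R(x')|\le c\,\Sigma_G(x-x')^2$, then $\|P_c(\phi R)\|_2\to0$.
\item[(c)] If $|\E\,\overline{R(x)}R(x')|\le c\,|\Sigma_G(x-x')|$, then $\|\M(\phi R)\|_2\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
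Put
\[
\Sigma(x)=\frac1n\sum_{k\in\Lambda}e^{ik\cdot x},\qquad N(q)=\frac1n\#\{k\in\Lambda:k+q\in\Lambda\}.
\]
The kernel of $P_c$ is $\eps\Sigma(x-x')$. We have $N\le\Sigma(0)\le c$, $\ \eps\int\Sigma^2=\Sigma(0)$ and $n^{-1}\sum_qN(q)=\Sigma(0)^2$. We claim that
\begin{equation}\label{N}
\sup_{|q|\ge\eps^{3/4}}N(q)\to0 .
\end{equation}
Indeed, if $k$ and $k+q$ lie in $\Lambda$, then $|2k\cdot q+|q|^2|\le2K\eps$. So $k$ lies in a slab of width at most $2K\eps^{1/4}$. By Lemma \ref{count}, the measure $n^{-1}\sum_{k\in\Lambda}\delta_k$ converges weakly to a multiple of $\varsigma$. If \eqref{N} failed, a subsequence of these slabs would converge to a hyperplane of positive $\varsigma$-measure. This is impossible for $d\ge2$.

There are at most $Cn\eps^{3d/4-1}=o(n)$ lattice vectors with $|q|<\eps^{3/4}$. The Fourier coefficients of $\Sigma_G^2$ lie between $0$ and $cN(q)/n$. Parseval's identity and \eqref{N} therefore give
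\begin{equation}\label{four}
\eps\int\Sigma_G^4\le\frac cn\sum_qN(q)^2\to0 .
\end{equation}

Let $\phi_q$ be the Fourier coefficients of $\phi$, so that $\sum_q|\phi_q|^2\le1$. By independence,
\[
\|P_c((\phi-\M\phi)G)\|_2^2\le c\sum_qN(q)\big(1-e^{-|q|^2/\eps}\big)^2\,\E|\phi_q|^2 .
\]
The bracket is at most $\eps^{1/2}$ for $|q|<\eps^{3/4}$, so (a) follows from \eqref{N}. For (b) we use
\[
\|P_c(\phi R)\|_2^2\le c\,\eps\int|\Sigma|\,\Sigma_G^2\le c\Big(\eps\int\Sigma^2\Big)^{1/2}\Big(\eps\int\Sigma_G^4\Big)^{1/2}\to0 .
\]
For (c), the kernel $p$ of $\M^2$ is a probability density bounded by $C\eps^{d/2}\le C\eps$. Hence, by Jensen's inequality,
\[
\|\M(\phi R)\|_2^2\le c\int p\,|\Sigma_G|\le c\Big(\eps\int\Sigma_G^4\Big)^{1/4}\to0 .\qedhere
\]
\end{proof}

Next we bound the residual of the ansatz. With $\bar v=b\cos(k_\eps\cdot x)$, equations \eqref{AE} and \eqref{zeta} show that $\bar v+\zeta$ solves \eqref{v} with the additional drift
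\begin{align*}
\Res={}&D^2\bar v+(\nu-\nu_\eps)(\bar v+\zeta)+\tfrac14b^3\cos(3k_\eps\cdot x)\\
&+\tfrac32b^2\cos(2k_\eps\cdot x)\,\zeta+3\bar v(\zeta^2-s)+(\zeta^3-3s\zeta).
\end{align*}

\begin{lemma}\label{res}
In the setting of Theorem \ref{thm1}, $\int_0^{T_0}\|(D^2+1)^{-1/2}\Res\|_2^2\,dT\to0$.
\end{lemma}

\begin{proof}
The field $\zeta(T)$ is centred Gaussian with covariance $\eps^{-1}\Gamma(T,D)$. By \eqref{Gam} and Lemma \ref{count} we have $\|\Res\|_2\le C$, so it suffices to treat a fixed $T$. We start from
\[
\|(D^2+1)^{-1/2}\Res\|_2\le\|P_c\Res\|_2+C/K .
\]
The first two terms of $\Res$ tend to zero, and $P_c$ annihilates the third for small $\eps$.

Put $G=P_c\zeta$ and $s_G=\E G(0)^2$. By Lemma \ref{count},
\[
\|\zeta-G\|_6\le CK^{-1/2}+o(1),\qquad |s-s_G|\le C/K+o(1).
\]
Replacing $(\zeta,s)$ by $(G,s_G)$ in the last three terms thus changes them by at most $CK^{-1/2}+o(1)$ in $\|\cdot\|_2$. After this replacement, Lemma \ref{nonres}(a) applies to the first of them, since $\M\cos(2k_\eps\cdot x)\to0$ uniformly. The fields $G^2-s_G$ and $G^3-3s_GG$ have covariances $2\Sigma_G^2$ and $6\Sigma_G^3$, so Lemma \ref{nonres}(b) applies to the other two. Letting $K\to\infty$ finishes the proof.
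\end{proof}

In the next three lemmas $v$ has law $\mu$. We begin with the upper bound on the free energy and the a priori estimates that it implies.

\begin{lemma}\label{upper}
We have $\limsup f_\eps\le\min F_\nu-\alpha$. Moreover,
\begin{equation}\label{apriori}
\|v\|_4\le C,\qquad \limsup_{\eps\to0}\|(1-P_c)v\|_2\le CK^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Given $(s,a)$, put $r=\alpha^2/s^2$ and let $\pi$ be $\gamma_r$ shifted by $\sqrt{2a}\cos(k_\eps\cdot x)$. By \eqref{dens} and the Cameron--Martin formula, $n^{-1}\Ent(\pi|\gamma_1)\to h(s)+a/2$. The means of $v^2$ and $v^4$ under $\pi$ converge to $s+a$ and $3s^2+6sa+\frac32a^2$. So the expression in \eqref{gibbs} tends to $F_\nu(s,a)-\alpha$, which proves the first claim.

Since $U(v)\ge v^4/8-C$, it follows that $\|v\|_4\le C$ and $\Ent(\mu|\gamma_1)\le Cn$. With the coupling \eqref{tal} for $r=1$ we get
\[
\|(1-P_c)v\|_2\le\|(1-P_c)\zeta\|_2+C/K,
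\]
and Lemma \ref{count} bounds the first term on the right.
\end{proof}

We now construct the splitting into pattern and background. For a random variable $Y$ defined jointly with $v$, introduce the fields
\[
m=\E[v\,|\,Y],\qquad z=v-m,\qquad S=\E[z^2\,|\,Y].
\]
By \eqref{apriori}, the norms $\|m\|_4$, $\|z\|_4$ and $\|S\|_2$ are bounded by a constant that does not depend on $Y$. We write $I(v;Y)$ for the mutual information.

\begin{lemma}\label{split}
One can choose $Y=Y_\eps$ such that $I(v;Y)=o(n)$ and, for every $\xi\in\R$,
\[
\big\|\E[e^{i\xi z}\,|\,Y]-e^{-\xi^2\M S/2}\big\|_1\to0 .
\]
\end{lemma}

\begin{proof}
We first fix an integer $K$.

\emph{Step 1: the observations.} Let $G_1,\dots,G_K$ be independent centred Gaussian fields with covariance $\eps^{-1}P_c$, independent of $v$. Put
\[
y_j=P_cv+KG_j,\qquad \mathscr F_j=\sigma(y_1,\dots,y_j).
\]
The mutual information is at most the mean relative entropy of the law of $(y_1,\dots,y_K)$ given $v$ with respect to the law of $(KG_1,\dots,KG_K)$. Therefore
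\begin{equation}\label{info}
I(v;y_1,\dots,y_K)\le K\,\frac{n\|P_cv\|_2^2}{2K^2}\le\frac{Cn}K .
\end{equation}
Let $m_j,z_j,S_j$ be the fields associated with $\mathscr F_j$. The martingales $m_j$ and $\E[v^2|\mathscr F_j]=S_j+m_j^2$ are bounded in $\|\cdot\|_2$ and have orthogonal increments. Hence there is a deterministic index $j<K$ at which both increments have norm at most $CK^{-1/2}$. For this $j$,
\begin{equation}\label{pigeon}
\|z_{j+1}-z_j\|_2+\|S_{j+1}-S_j\|_1\le CK^{-1/2}.
\end{equation}
Conditional expectations commute with $P_c$. Thus \eqref{apriori} gives, for all $l\le K$,
\begin{equation}\label{offshell}
\|(1-P_c)z_l\|_2\le CK^{-1/2}+o(1).
\end{equation}

\emph{Step 2: an estimator built from one more observation.} Let $\psi$ be an $\mathscr F_j$-measurable complex field with $|\psi|\le1$. All $o(1)$ terms below are uniform in $\psi$ and locally uniform in $\xi$. Write $G=G_{j+1}$ and define
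\[
\phi=\psi\,e^{i\xi P_cz_j},\qquad
\hat\phi=\psi\exp\Big(i\xi(y_{j+1}-P_cm_j)+\tfrac12\xi^2K^2\Sigma_G(0)\Big).
\]
The field $\phi$ is independent of $G$. The field $\hat\phi$ is bounded and $\mathscr F_{j+1}$-measurable. They are related by
\[
\hat\phi=\phi\,(1+i\xi KG+R),\qquad R=e^{i\xi KG+\xi^2K^2\Sigma_G(0)/2}-1-i\xi KG .
\]
With $\omega=\xi^2K^2\Sigma_G(x-x')$, the covariance of $R$ is $e^\omega-1-\omega$, and that of $i\xi KG+R$ is $e^\omega-1$. Lemma \ref{nonres} therefore yields
\begin{equation}\label{est}
\big\|P_c\big(\hat\phi-\phi-i\xi K(\M\phi)G\big)\big\|_2\to0,\qquad \|\M\hat\phi-\M\phi\|_2\to0 .
\end{equation}
Let $\beta$ be the pointwise projection of $\M\hat\phi$ onto the closed unit disc. Then $\beta$ is $\mathscr F_{j+1}$-measurable. Since $|\M\phi|\le1$, the field $\beta-\M\phi$ is bounded by $2$ and tends to zero in $\|\cdot\|_2$. Hence
\begin{equation}\label{beta}
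\|\beta-\M\phi\|_4\to0 .
\end{equation}

\emph{Step 3: the Stein equation.} Put $w=P_cz_{j+1}$. As $\E[w|\mathscr F_{j+1}]=0$, we have $\bE[\hat\phi w]=0$. Using $w=P_cw$, then \eqref{est}, and then \eqref{beta} with $\|G\|_4\le c$, we obtain
\[
0=\bE[\phi w]+i\xi\,\bE[\beta\,KG\,w]+o(1).
\]
Now $KG=(y_{j+1}-P_cm_{j+1})-w$, and the bracket is $\mathscr F_{j+1}$-measurable. Consequently
\begin{equation}\label{stein0}
\bE[\phi w]=i\xi\,\bE[\beta w^2]+o(1).
\end{equation}
Write $\approx$ for equality up to $CK^{-1/2}+o(1)$. By \eqref{offshell}, \eqref{pigeon}, \eqref{beta} and the symmetry of $\M$,
\[
\bE[\beta w^2]\approx\bE[\beta z_{j+1}^2]=\bE[\beta S_{j+1}]\approx\bE[\beta S_j]\approx\bE[(\M\phi)S_j]=\bE[\phi\,\M S_j].
\]
Likewise $\bE[\phi w]\approx\bE[\phi z_j]$. Finally, $\|\phi-\psi e^{i\xi z_j}\|_2\le|\xi|\,\|(1-P_c)z_j\|_2$. Thus \eqref{stein0} becomes
\[
\Big|\bE\big[\psi\,(z_j-i\xi\M S_j)\,e^{i\xi z_j}\big]\Big|\le C(1+\xi^2)K^{-1/2}+o(1).
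\]
Let $\chi(\xi)=\E[e^{i\xi z_j}|\mathscr F_j]$. Taking the supremum over $\psi$ shows that the same bound holds for $\|\chi'(\xi)+\xi(\M S_j)\chi(\xi)\|_1$. Since $\chi(0)=1$ and $\M S_j\ge0$, variation of constants gives
\[
\big\|\chi(\xi)-e^{-\xi^2\M S_j/2}\big\|_1\le C|\xi|(1+\xi^2)K^{-1/2}+o(1).
\]
We take $Y=(y_1,\dots,y_j)$ and let $K=K_\eps\to\infty$ so slowly that the last $o(1)$ term is at most $1/K$ for $|\xi|\le K$. Together with \eqref{info}, this proves the lemma.
\end{proof}

From now on $Y$ is chosen as in Lemma \ref{split}, and $\pi_Y$ denotes the conditional law of $z$ given $Y$. The next lemma bounds the entropy of the background in terms of its variance.

\begin{lemma}\label{entropy}
We have
\begin{equation}\label{fsplit}
f_\eps\ge\frac1n\E\Ent(\pi_Y|\gamma_1)+\frac12\|m\|_2^2+\bE\,U(v)-o(1).
\end{equation}
If $\eta\in(0,1)$ is fixed and $\rho$ is a $Y$-measurable field with values in $[\eta,1/\eta]$, then
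\begin{equation}\label{entlow}
\frac1n\E\Ent(\pi_Y|\gamma_1)\ge\bE\Big[\alpha(\sqrt\rho-1)+\frac{1-\rho}2z^2\Big]-o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu_Y$ be the conditional law of $v$. The chain rule for the entropy and the Cameron--Martin formula give
\begin{align*}
\Ent(\mu|\gamma_1)+I(v;Y)&=\E\Ent(\mu_Y|\gamma_1)\\
&=\E\Ent(\pi_Y|\gamma_1)+\frac n2\big(\|Dm\|_2^2+\|m\|_2^2\big).
\end{align*}
Now \eqref{fsplit} follows from \eqref{gibbs} and $I(v;Y)=o(n)$.

For \eqref{entlow} we condition on $Y$ and apply the entropy inequality
\[
\Ent(\pi_Y|\gamma_1)\ge\int Q\,d\pi_Y-\log\int e^Qd\gamma_1,\qquad Q(z)=\frac n2\langle(1-\rho)z^2\rangle .
\]
The Gaussian integral equals
\begin{align*}
-2\log\int e^Qd\gamma_1&=\log\det\big[(D^2+\rho)(D^2+1)^{-1}\big]\\
&=\int_0^\infty\Tr\big(e^{-\tau(D^2+1)}-e^{-\tau(D^2+\rho)}\big)\frac{d\tau}\tau .
\end{align*}
The second equality follows by differentiating along $1+\theta(\rho-1)$ in $\theta\in[0,1]$, using that $(D^2+\eta)^{-1}$ is of trace class. By the Golden--Thompson inequality,
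\[
\Tr e^{-\tau(D^2+\rho)}\le\sum_ke^{-\tau D_k^2}\langle e^{-\tau\rho}\rangle .
\]
Integration in $\tau$ gives $-\log\int e^Qd\gamma_1\ge n\langle\ell_\eps(\rho)\rangle$, and \eqref{entlow} follows from \eqref{dens}.
\end{proof}

It remains to identify the best pattern. That stripes are preferred is classical, and the rigidity argument below is of the type familiar from Modica's gradient bound \cite{Mo}. We give a proof in the form that we need.

\begin{lemma}\label{stripes}
Let $m$ be a smooth stationary real random field on $\R^d$ with $\Delta m=-m$. Suppose that $m(0)$ and $\nabla m(0)$ have finite fourth moments, and put $a=\E m(0)^2$. Then
\[
\E m(0)^4\ge\tfrac32a^2 .
\]
If equality holds, then almost surely $m(x)=\sqrt{2a}\cos(k\cdot x+\varphi)$ with $|k|=1$.
\end{lemma}

\begin{proof}
By stationarity $\E\operatorname{div}(m^3\nabla m)=0$, that is, $3\E m^2|\nabla m|^2=\E m^4$. The Fourier transform of $m$ is supported on the unit sphere. So the spectral measure of $m^2-a$ is supported in $\{|q|\le2\}$, and
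\[
\tfrac43\E m^4=\E|\nabla(m^2)|^2\le4\,\E(m^2-a)^2=4\,\E m^4-4a^2 .
\]
This is the inequality.

In the case of equality the spectral measure is carried by $\{|q|=2\}$. Then $(\Delta+4)(m^2-a)=0$, which reads $|\nabla m|^2+m^2=2a$. We may assume $a>0$. As $m$ is not a nonzero constant, there is a ball on which $m^2<2a$. On this ball write $m=\sqrt{2a}\cos\vartheta$. The two equations for $m$ give $|\nabla\vartheta|=1$ and $\Delta\vartheta=0$. Hence $|\nabla^2\vartheta|^2=\frac12\Delta|\nabla\vartheta|^2=0$, and $\vartheta$ is affine. The formula for $m$ extends to $\R^d$ by real analyticity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{min}]
For fixed $s$ the minimum over $a$ is attained only at $a=\frac23(\nu-3s)_+$. Its value is
\[
\Phi(s)=\frac{\alpha^2}{2s}-\frac\nu2s+\frac34s^2-\frac16(\nu-3s)_+^2,\qquad 2\Phi'(s)=|3s-\nu|-\frac{\alpha^2}{s^2}.
\]
For $\nu\le\nu_*$ the function $\Phi$ decreases up to $s_0$ and increases afterwards. For $\nu>\nu_*$ its local minima are $s_1<s_0$, with
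\[
\Phi(s_0)=\frac{\alpha^2}{s_0}-\frac34s_0^2,\qquad \Phi(s_1)=\frac{\alpha^2}{s_1}+\frac34s_1^2-\frac{\nu^2}6 .
\]
The difference $\Phi(s_1)-\Phi(s_0)$ is positive at $\nu_*$ and negative for large $\nu$. Its derivative in $\nu$ is
\[
-\frac12(s_1+a_1-s_0)=-\frac{\alpha^2}6\big(s_1^{-2}-s_0^{-2}\big)<0 .
\]
So it has exactly one zero. To locate it, put $t=s_1/s_0\in(0,1)$. The equations for $s_0$ and $s_1$ give
\[
\alpha^2=3s_0^3\,\frac{t^2(1-t)}{1+t^2},\qquad \nu=3s_0\,\frac{1+t^3}{1+t^2}.
\]
The condition $\Phi(s_0)=\Phi(s_1)$ becomes
\[
4t(1-t)^2(1+t^2)+(1+t^2)^3-2(1+t^3)^2=0 .
\]
In terms of $\sigma=t+1/t>2$ this is $(\sigma-2)(\sigma^2-2\sigma-2)=0$, so $\sigma=1+\sqrt3$. Then
\[
\frac{\nu^3}{\alpha^2}=9\,\frac{(\sigma+2)^{3/2}(\sigma-1)^3}{(\sigma-2)^{1/2}\sigma^2}=\frac{3^{17/4}}{\sqrt2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The error $e=v-\bar v-\zeta$ vanishes at $T=0$ and solves
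\[
\partial_Te=-D^2e+\nu_\eps e-\big(v^3-(\bar v+\zeta)^3\big)-\Res .
\]
The cubic term is monotone, and
\[
|\langle e\Res\rangle|\le\langle(De)^2+e^2\rangle+\tfrac14\big\langle|(D^2+1)^{-1/2}\Res|^2\big\rangle .
\]
Therefore
\[
\tfrac12\partial_T\langle e^2\rangle\le(\nu_\eps+1)\langle e^2\rangle+\tfrac14\big\langle|(D^2+1)^{-1/2}\Res|^2\big\rangle .
\]
Gronwall's inequality and Lemma \ref{res} give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
It suffices to show that every sequence $\eps\to0$ has a subsequence along which the assertions hold.

\emph{Step 1: local limits.} Let $\Pi$ be a fixed Fourier multiplier whose symbol is smooth, radial, compactly supported, and equal to one near the unit sphere. Splitting $v=P_cv+(1-P_c)v$ and letting $K\to\infty$ in \eqref{apriori}, we find
\begin{equation}\label{Pi}
\|(1-\Pi)v\|_2+\|(1+\Delta)\Pi v\|_2\to0 .
\end{equation}
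The same then holds for $m$ and $z$. All derivatives of $\Pi m$ and $\Pi z$ are bounded in $\|\cdot\|_4$.

Let $X$ be uniform on $\mathbb T_L$ and independent of everything else. The triples
\[
\big(\Pi m(X+\cdot),\ \Pi z(X+\cdot),\ \M S(X)\big)
\]
are tight in $C^\infty(\R^d)^2\times\R$. Pass to a subsequence along which they converge in law to $(m_*,z_*,S_*)$. Since $\mu$ is translation invariant, \eqref{Pi} shows that the finite-dimensional distributions of $v$ converge to those of $v_*=m_*+z_*$. The limit has the following properties.

\begin{itemize}
\item By \eqref{Pi}, $\Delta m_*=-m_*$. By Fatou's lemma, $m_*(0)$ and $\nabla m_*(0)$ have finite fourth moments.
\item We have $\|\nabla\M S\|_2\le C\eps^{1/2}$. Thus $(m_*(x+\cdot),S_*)$ has the same law for all $x$, and $m_*$ is stationary conditionally on $S_*$.
\item Given $(m_*,S_*)$, the variable $z_*(0)$ is centred Gaussian with variance $S_*$. This follows by testing Lemma \ref{split} with bounded continuous functions of $(\Pi m(X+\cdot),\M S(X))$, which are measurable with respect to $(X,Y)$.
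\end{itemize}

\emph{Step 2: the lower bound.} Put $a_*=\E[m_*(0)^2\,|\,S_*]$. The bounds in $\|\cdot\|_4$ make the squares uniformly integrable, so
\begin{equation}\label{second}
\|m\|_2^2\to\E a_*,\qquad \|z\|_2^2\to\E S_*,\qquad \|v\|_2^2\to\E(S_*+a_*).
\end{equation}
Fatou's lemma, the Gaussian law of $z_*(0)$, and Lemma \ref{stripes} applied conditionally on $S_*$ give
\begin{equation}\label{fourth}
\begin{aligned}
\liminf\|v\|_4^4&\ge\E\big[m_*(0)^4+6m_*(0)^2S_*+3S_*^2\big]\\
&\ge\E\big[\tfrac32a_*^2+6a_*S_*+3S_*^2\big].
\end{aligned}
\end{equation}

Let $h_\eta(s)\ge0$ be the supremum in \eqref{h} restricted to $r\in[\eta,1/\eta]$. It is attained at a point $r_\eta(s)$ that depends continuously on $s\ge0$. We use \eqref{entlow} with $\rho=r_\eta(\M S)$. By uniform integrability and Step 1, the right-hand side converges to $\E h_\eta(S_*)$. Monotone convergence as $\eta\to0$ yields
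\begin{equation}\label{entlim}
\liminf\frac1n\E\Ent(\pi_Y|\gamma_1)\ge\E h(S_*).
\end{equation}
The left-hand side is finite by \eqref{fsplit} and Lemma \ref{upper}, so $S_*>0$ almost surely.

Inserting \eqref{second}, \eqref{fourth} and \eqref{entlim} into \eqref{fsplit}, we arrive at
\[
\liminf f_\eps\ge\E F_\nu(S_*,a_*)-\alpha\ge\min F_\nu-\alpha .
\]
Together with Lemma \ref{upper}, this proves the convergence of the free energy.

\emph{Step 3: the case of equality.} Since the two bounds match, $(S_*,a_*)$ is almost surely a minimizer of $F_\nu$. Also, the lower limits in \eqref{fourth} and \eqref{entlim} are limits, and all inequalities there are equalities. By Lemma \ref{stripes},
\[
m_*(x)=\sqrt{2a_*}\cos(k\cdot x+\varphi),\qquad |k|=1 .
\]
Conditional stationarity allows us to take $\varphi$ uniform and independent of $(k,S_*)$. With Lemma \ref{min} and the law of $z_*(0)$, this proves (iii).

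Let now $\nu\ne\nu_c$. Then $(S_*,a_*)$ equals the unique minimizer $(s,a)$, and the convergence of the moments is contained in \eqref{second} and \eqref{fourth}. Put $r=\alpha^2/s^2$. By \eqref{dens},
\begin{align*}
\frac1n\E\Ent(\pi_Y|\gamma_r)&=\frac1n\E\Ent(\pi_Y|\gamma_1)-\frac{1-r}2\|z\|_2^2-\ell_\eps(r)\\
&\to h(s)-\frac{1-r}2s-\alpha(\sqrt r-1)=0 .
\end{align*}
We apply \eqref{tal} conditionally on $Y$. This gives a field $\zeta$ with law $\gamma_r$, independent of $Y$, such that $\|z-\zeta\|_2\to0$. Because $\zeta$ is stationary, $\zeta(X+\cdot)$ is independent of $(X,Y)$. Its finite-dimensional distributions converge to those of $\sqrt s\,\mathcal B$. Hence $z_*$ is a copy of $\sqrt s\,\mathcal B$ that is independent of $m_*$. This proves (i) and (ii).
\end{proof}

\section{Example -- convection rolls and lamellae}

In applications the equation is written with a control parameter $\delta$ and a temperature $\theta$,
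\[
du=\big[-(1+\Delta)^2u+\delta u-u^3\big]dt+\sqrt{2\theta}\,dW .
\]
This is \eqref{SH} with $\eps=\theta^{1/3}$ and $\nu=\delta\theta^{-2/3}$. The case $d=2$ models convection rolls, and $d=3$ models the lamellar phase of a symmetric diblock copolymer. Assumption 1 asks that $L\gg\theta^{-1/3}$.

By the proof of Lemma \ref{min}, at the threshold the ratio $t=s_1/s_0$ solves $t+1/t=1+\sqrt3$, so $t\approx0.4354$. Our theorems give the following leading-order values as $\theta\to0$, rounded to three decimals.

\begin{center}
\begin{tabular}{lcc}
\hline
 & $d=2$ & $d=3$\\
\hline
striped equilibrium exists from $\delta/\theta^{2/3}=\nu_*$ & $1.560$ & $0.727$\\
transition at $\delta/\theta^{2/3}=\nu_c$ & $1.676$ & $0.782$\\
$\E u^2/\theta^{2/3}$ just below the transition & $0.614$ & $0.286$\\
$\E u^2/\theta^{2/3}$ just above the transition & $0.850$ & $0.396$\\
stripe amplitude$/\theta^{1/3}$ just above the transition & $1.080$ & $0.737$\\
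\hline
\end{tabular}
\end{center}

In both dimensions the mean square of the field jumps by about $38\%$, and the kurtosis $\E u^4/(\E u^2)^2$ drops from $3$ to about $2.30$. The threshold can be written as $\nu_c\approx2.0308\,(3\alpha)^{2/3}$, which is the value predicted by the Hartree theory \cite{Br,FH}.

\end{document}
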